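# Rate of convergence of Kähler–Ricci flow on Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every Fano manifold the $H$-functional converges along Kähler–Ricci flow at the rate $t^{-2}$, and that the anticanonically embedded manifolds converge to the soliton limit at the rate $t^{-1/2}$. The limit may be singular and the manifold may be K-unstable. The exponent $2$ is optimal whenever the second step of the degeneration is non-trivial.

## 1. Introduction

This paper studies how fast the Kähler–Ricci flow
$$\partial_t\omega_t=-\mathrm{Ric}(\omega_t)+\omega_t,\qquad \omega_0\in 2\pi c_1(M),$$
converges on an arbitrary Fano manifold $M$ of dimension $n$. Let $h_t$ be the Ricci potential, normalized by $\int e^{h_t}\omega_t^n=V=\int\omega_t^n$. The quantity
$$H(t)=\frac1V\int_M h_te^{h_t}\omega_t^n$$
decreases to a limit $H_\infty$. The flow converges to a Kähler–Ricci soliton on a $\mathbb Q$-Fano variety $Y$, with vector field $\xi$, and $Y$ is reached by two degenerations $M\rightsquigarrow W\rightsquigarrow Y$. For a suitable $r$, embed $M$ by an $L^2$-orthonormal basis of $H^0(M,-rK_M)$, transported in time without rotation. Let $x_t$ be the resulting point of the Hilbert scheme. We will prove

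**Theorem 1.1.** *For any Fano manifold and any initial metric there is a constant $C$ such that*
$$0\le H(t)-H_\infty\le Ct^{-2},\qquad t\ge1 .$$
*Moreover, $x_t$ converges to a point representing $Y$, and the length of this curve after time $t$ is at most $Ct^{-1/2}$.*

Tian and Zhu [TZ] proved exponential convergence when $M$ is Kähler–Einstein. They also showed that if one flow converges smoothly to a Kähler–Einstein metric, possibly for another complex structure, then every flow does. Solitons were treated in [TZZZ], [DS]. In general, existence and uniqueness of the limit, and its independence of the initial metric, are due to [CW], [Ba], [CSW], [HL] (see also [TZh], [WZ]). These general results give no rate.

Near a smooth Kähler–Einstein metric, Sun and Wang [SW] obtained a polynomial rate from a Łojasiewicz inequality. Recently Lam [La] described the flow up to bounded distance, by the iterated logarithms of [HKKP], when $M$ is K-semistable and $Y$ is smooth. His description is finer than ours in that setting. We know of no earlier rate for singular $Y$.

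The first estimate in Theorem 1.1 is sharp:

**Theorem 1.2.** *Suppose that $(W,\xi)$ is not isomorphic to $(Y,\xi)$. Then for any initial metric there are $c,C>0$ such that, for large $T$,*
$$c\log T\le\int_1^T\sqrt{H(t)-H_\infty}\,dt\le C\log T .$$
*In particular $\limsup t^2(H(t)-H_\infty)>0$.*

The following covers the manifolds of [TZ, Theorem 1.2] and makes [TZ, Proposition 4.2] quantitative.

**Corollary 1.3.** *If $M$ is K-semistable, then*
$$\|h_t\|_{C^0}+\|\nabla h_t\|_{C^0}+\|\Delta h_t\|_{C^0}\le C/t,$$
*and the K-energy is within $C/t$ of its limit. If $M$ has no Kähler–Einstein metric, then $\limsup t\|h_t\|_{L^2}>0$.*

We do not prove a lower bound at every time, nor a faster rate when $W\cong Y$.

Our proof replaces the Łojasiewicz inequality by a comparison with a function $\Psi$ on the Hilbert scheme. This function is a diastasis, in the sense of Calabi, for a family of log Calabi–Yau pairs, and Hodge theory shows that $\log\Psi$ is almost plurisubharmonic (psh). The comparison rests on Berndtsson's curvature formula [Be]. We also adapt the quantized weighted energy of [BW], the convexity argument of [He], [DS] for $H$, and Kołodziej's iteration [Ko].

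Section 2 states the two main propositions. Sections 3 and 4 give estimates for the Ding functional and its quantization. The propositions are proved in Sections 5 and 6, and the theorems in Sections 7 and 8. Section 9 is an appendix containing the $C^0$-estimates.

## 2. An approach to Theorem 1.1

Metrics $\phi$ on $-K_M$ are written additively, so $e^{-\phi}$ is a volume form. Put
$$L(\phi)=-\log\int e^{-\phi},\qquad \mu_\phi=e^{L(\phi)-\phi},\qquad MA(\phi)=\omega_\phi^n/V .$$
We normalize the flow by $\dot\phi_t=H_\infty-h_t$ and set $m(t)=\sqrt{H(t)-H_\infty}$. Then $\mu_{\phi_t}=e^{h_t}MA(\phi_t)$ and $\frac d{dt}L(\phi_t)=-m^2$.

Throughout, $k$ is a multiple of $r$, $V_k=H^0(M,-kK_M)$ and $d_k=\dim V_k$. For a positive Hermitian form $G$ on $V_k$ with orthonormal basis $s_i$, put $FS(G)=\frac1k\log\sum|s_i|^2$. Let $d(G,G')$ be the least $b$ with $e^{-bk}G\le G'\le e^{bk}G$. The flow defines
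$$G_{k,t}(s)=\int|s|^2e^{-k\phi_t}MA(\phi_t).$$
A basis $\mathbf s$ of $V_r$ gives the metric $\phi_{FS}=\frac1r\log|\mathbf s|^2$ and a point of a $GL_{N+1}$-orbit $O$ in the Hilbert scheme of $\mathbb P^N$. The curve $x_t$ comes from $G_{r,t}$-orthonormal bases whose velocity matrix is Hermitian.

For a suitable large $r$ the following facts are known.

**(A)** ([ST], [CW], [TZh]) $|h_t|\le C$. For a $G_{r,t}$-orthonormal basis, $|\phi_{FS}-\phi_t|\le C$ and $\sum|\nabla s_i|^2e^{-r\phi_t}\le C$.

**(B)** ([CW], [CSW], [DS]) $Y\subset\mathbb P^N$ is embedded by $|-rK_Y|$; let $o$ be its Hilbert point. The soliton metric $\phi_Y$ is continuous, and is smooth and Kähler on $Y^{reg}$. Its Ricci potential is $H_\infty-\theta$, where $\theta$ is the Hamiltonian of the canonical lift of $\xi$, so $\int\theta\,d\mu_{\phi_Y}=0$. The field $\xi$ generates a torus $\mathbb T$. The stabilizer $A$ of $o$ in the centralizer $GL_\xi$ is reductive. Its maximal compact subgroup $A_c=A\cap U(N+1)$ preserves $\phi_Y$.

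**(C)** ([CSW]) $V_r$ has a decreasing filtration $\mathcal F$ with the same weights $\lambda_i$ as $\xi$ on $H^0(Y,-rK_Y)$. Suitable $G_{r,t}$-orthonormal bases adapted to $\mathcal F$ give points $x_t'\to o$. Write $e^{\sigma\xi}$ for $s_i\mapsto e^{\sigma\lambda_i/2}s_i$. The limits $\bar x_t=\lim_{\sigma\to\infty}e^{\sigma\xi}x'_t$ lie in one $GL_\xi$-orbit $O_W$, represent $W$, and tend to $o$.

**(D)** ([HL], [BLXZ, Theorem 1.2]) The weight filtration of $\xi$ is the unique minimizer of the non-Archimedean $H$-functional on $Y$, so $\mathrm{Aut}(Y)$ preserves it. Thus the stabilizer of $o$ lies in the parabolic subgroup $P$ that preserves the filtration.

Now $\mathcal F$ induces a filtration of each $V_k$, with graded space $H^0(W,-kK_W)$. We again call its weights $\lambda_i$, and put $g_i=e^{-\lambda_i/k}/\sum_je^{-\lambda_j/k}$. The numbers $\lambda_i/k$ are bounded and equidistribute to the law of $\theta$ under $MA(\phi_Y)$. Hence
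$$g_i\asymp d_k^{-1},\qquad \frac1{d_k}\sum e^{-\lambda_i/k}\to e^{-H_\infty},\qquad \sum g_i\log(d_kg_i)\to H_\infty. \tag{2.1}$$
Let $G^\lambda$ be the quotient form on $\mathcal F^\lambda/\mathcal F^{>\lambda}$. Up to an additive constant, define
$$E_k(G)=-\frac1k\sum_\lambda g_\lambda\log\det G^\lambda,\qquad \mathcal D_k(G)=L(FS(G))-E_k(G).$$
The functional $\mathcal D_k$ is invariant under scaling of $G$. We will estimate
$$F(t)=\sup_{t'>t}\ \limsup_{k\to\infty}\big(\mathcal D_k(G_{k,t})-\mathcal D_k(G_{k,t'})\big),$$
which is at least $\int_t^\infty m^2$ by Lemma 4.1.

First we join the flow to $o$ by holomorphic discs, using the slice argument of [Do], [CSW].

**Lemma 2.1.** *Let $t$ be large and $x=\kappa x_t'$, with $\kappa\in U(N+1)$ close to the identity. There are a matrix $a$ with $e^{-a}\kappa\in P$ and a one-parameter subgroup $\chi$ of $A$ such that $\gamma(\tau)=\chi(\tau)e^{-a}x$ satisfies*
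$$|a|\le C|x-o|,\qquad |\gamma(\tau)-o|\le C|\tau|\,|x-o|\quad(|\tau|\le1).$$
*Moreover $\chi(S^1)\subset A_c$, and the weights of $\chi$ are uniformly bounded.*

*Proof.* Let $\mathfrak m\subset\mathfrak{gl}_{N+1}$ be an $A$-invariant complement to the stabilizer algebra of $o$. In Plücker space take an $A$-invariant affine slice $\mathbb S$ to the orbit of $o$, regarded as a representation of $A$ with origin $o$. Then $(a,p)\mapsto e^ap$ is an equivariant chart on $\mathfrak m\times\mathbb S$. Write $x=e^ap$.

The points whose limit under $e^{\sigma\xi}$ has the same weight as $o$ form a $P$-invariant set containing $x'_t$. In the chart, this set consists of the pairs with no expanding component. Write $e^{-a}\kappa=e^b\kappa'$, with $b\in\mathfrak m$ small and $\kappa'$ in the stabilizer of $o$. By (D), the point $e^{-b}p=\kappa'x_t'$ is in this set. So $e^b\in P$, and $p$ has no expanding component.

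The $\xi$-invariant component $p_0$ of $p$ lies in $O_W$. By transversality and a dimension count, near $o$ the set $O_W\cap\mathbb S$ lies in finitely many $A$-orbits. Hence $o\in\overline{Ap_0}$ once $p_0$ is small. By the Hilbert–Mumford criterion, $p_0$ has positive weights for some $\chi$, taken from a finite list up to $A_c$-conjugacy. Adding to $\chi$ a large multiple of a cocharacter of $\mathbb T$ close to $\xi$ makes all weights of $p$ positive. ∎

**Proposition 2.2.** *There is a psh $C^2$ function $\phi_*$ on $\mathbb C^{N+1}\setminus0$, with $\phi_*(cz)=\phi_*(z)+\frac1r\log|c|^2$, and a $C^2$ function $\Psi\ge0$ on a neighborhood of $o$ in $O$, with the following properties. The difference $\Psi-L(\phi_*(\mathbf s))$ is pluriharmonic in the basis $\mathbf s$. With $R=-\log|x-o|$,*
$$\Psi\le Ce^{-cR},\qquad |\partial\Psi|^2\le(1+CR^{-2})\,\Psi\,\partial\bar\partial\Psi. \tag{2.2}$$

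**Corollary 2.3.** *The discs of Lemma 2.1 satisfy $\Psi(\gamma(\tau))\le|\tau|^{c'}\sup_{|\tau'|=1}\Psi(\gamma(\tau'))$ for a uniform $c'>0$.*

*Proof.* Work on the cylinder with $\sigma=-\log|\tau|$, where $R\ge1+\sigma$. By (2.2),
$$\Delta\log\Psi\ge-C(1+\sigma)^{-2}|\nabla\log\Psi|^2.$$
Define $f(\sigma)$ by $f(0)=0$ and $-1/f'=2/c+2C/(1+\sigma)$. Then $f''=-2C(1+\sigma)^{-2}f'^2$, so $\log\Psi-f$ has no interior maximum. It tends to $-\infty$ as $\sigma\to\infty$, and $f\le-c'\sigma$. ∎

The main estimate is

**Proposition 2.4.** *For the discs of Lemma 2.1 and all $\sigma\ge0$,*
$$F(t)\le C(1+\sigma)\,m(t)+C\sup_{0<|\tau|\le e^{-\sigma}}\Psi(\gamma(\tau)).$$

## 3. The functional $L$

Given a Kähler metric $\omega$ and a complex function $u$, put $Z=\omega^{i\bar j}u_{\bar j}\partial_i$. The first lemma is a form of Berndtsson's formula. It is important that $\omega$ is arbitrary.

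**Lemma 3.1.** *Let $\varphi(z)$, $z\in\mathbb C$, be a $C^2$ family of metrics on $-K_M$, and let $\mathsf v=\partial_z-Z$. Then*
$$\partial_z\partial_{\bar z}L(\varphi)\le\int\big(\partial\bar\partial\varphi(\mathsf v,\bar{\mathsf v})+|\bar\partial Z|_\omega^2\big)\,d\mu_\varphi ,$$
*and equality holds for some $u$.*

*Proof.* Let $b=\varphi_z-\int\varphi_z\,d\mu_\varphi$, so that $L_{z\bar z}=\int(\varphi_{z\bar z}-|b|^2)\,d\mu_\varphi$. Let $\operatorname{div}Z=\partial_iZ^i-Z^i\varphi_i$. Since $Z$ is a gradient, $Z^i_{\bar j}\overline{Z^j_{\bar i}}=|\bar\partial Z|_\omega^2$. Integrating by parts,
$$\int|\operatorname{div}Z|^2d\mu_\varphi=\int\big(\varphi_{i\bar j}Z^i\bar Z^j+|\bar\partial Z|_\omega^2\big)\,d\mu_\varphi, \tag{3.1}$$
and $\int b\,\overline{\operatorname{div}Z}\,d\mu_\varphi=-\int\bar Z^j\varphi_{z\bar j}\,d\mu_\varphi$. So the two sides in the lemma differ by $\int|b+\operatorname{div}Z|^2d\mu_\varphi$. The operator $u\mapsto\operatorname{div}Z$ is elliptic and self-adjoint, with the constants as kernel. Hence $\operatorname{div}Z=-b$ is solvable. ∎

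In particular, $L$ is subharmonic along psh families.

**Lemma 3.2.** *Let $\omega=\omega_\psi$ and let $\varphi$ be psh. For $s\in V_k$ put $\hat us=\nabla_Zs+kus$, where $\nabla$ is the connection of $k\psi$. There is an endomorphism $B$ of $V_k$ with*
$$\int|\hat us-Bs|^2e^{-k\psi}d\mu_\varphi\le\frac1k\int|\bar\partial Z\cdot\nabla s|^2e^{-k\psi}d\mu_\varphi .$$

*Proof.* We have $\bar\partial(\hat us)=\bar\partial Z\cdot\nabla s$. Apply Hörmander's estimate with the weight $k\psi+\varphi$. ∎

For a basis $\mathbf s$, the vector $\hat u\mathbf s$ equals $Z\mathbf s$ modulo $\mathbf s$. So along the family $\mathbf s+zB\mathbf s$, the image of $\mathsf v$ in projective space is represented by $B\mathbf s-\hat u\mathbf s$.

**Lemma 3.3.** *For large $t$, $|\dot x_t|^2\le-CH'(t)$. The same bound holds for $\partial\bar\partial\Psi(\dot x_t,\dot x_t)$ where $\Psi$ is defined, and for every unitary translate of the curve.*

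*Proof.* Write $\mu=\mu_{\phi_t}$ and $\omega=\omega_t$. From $\dot h=\Delta h+h-H$ and $\dot\mu=(h-H)\mu$ we get
$$-H'=\int\big(|\bar\partial h|^2-(h-H)^2\big)\,d\mu .$$
By (3.1), the nonzero eigenvalues $\nu_j$ of $u\mapsto-\operatorname{div}Z$ are at least $1$. Expand $\dot\phi=f_0+\sum f_j$ in eigenfunctions, with $f_0$ constant. Then $-H'=\sum(\nu_j-1)\|f_j\|^2$. For $u=f_0+\sum f_j/\nu_j$, formula (3.1) gives
$$\|\bar\partial Z\|^2,\quad\|u-\dot\phi\|^2,\quad\|\bar\partial(u-\dot\phi)\|^2\ \le\ -H'.$$
For the $L^2$ product of $(\phi_t,MA(\phi_t))$ we have
$$\langle2\dot s_i,s_j\rangle=\langle(r\dot\phi-\Delta\dot\phi)s_i,s_j\rangle,\qquad\langle\hat us_i,s_j\rangle=\langle(ru-\Delta u)s_i,s_j\rangle .$$
Integrate the Laplacian terms by parts and use (A). This shows that the holomorphic projection of $\hat us_i$ is within $C\sqrt{-H'}$ of $2\dot s_i$. By Lemma 3.2 and (A),
$$\|\hat u\mathbf s-2\dot{\mathbf s}\|_{L^2}^2\le-CH'.$$

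Lemma 3.1 for $\phi_*(\mathbf s+2z\dot{\mathbf s})$ now bounds $\partial\bar\partial\Psi$, since $\partial\bar\partial\phi_*\le C\omega_{FS}$. If a polynomial $f$ vanishes on $M$, then $df(\hat u\mathbf s)=0$. So $\|df(\dot{\mathbf s})\|_{L^2}\le C\sqrt{-H'}\,|f|$ in any fixed degree. By Lemma 9.1(b), this bounds the velocity of the ideal in its Grassmannian. ∎

## 4. Estimates for $\mathcal D_k$

In this section $o(1)$ refers to $k\to\infty$ on a bounded time interval. By the Bergman kernel expansion, $e^{k(FS(G_{k,t})-\phi_t)}=d_k(1+o(1))$.

**Lemma 4.1.** *Let $s_i$ be a $G_{k,t}$-orthonormal basis adapted to $\mathcal F$. Put $h_i=\langle h_ts_i,s_i\rangle$ and $p_i=e^{h_i}/\sum e^{h_j}$. Then*
$$\frac d{dt}E_k(G_{k,t})\ge\sum g_i\log\frac{g_i}{p_i}-o(1).$$
*In particular $F(t)\ge\int_t^\infty m^2$.*

*Proof.* The derivative is $H_\infty-\sum g_ih_i+O(1/k)$, and
$$\sum g_ih_i=\sum g_i\log(d_kg_i)+\log\frac{\sum e^{h_i}}{d_k}-\sum g_i\log\frac{g_i}{p_i}.$$
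By Jensen's inequality, $d_k^{-1}\sum e^{h_i}\le\int e^hMA+o(1)=1+o(1)$. Now use (2.1). ∎

Fix the data of Lemma 2.1. Choose cocharacters $\chi_1,\dots,\chi_l$ of $\mathbb T$ close to the direction $\xi$, with $\xi$ in the interior of their cone. The map
$$(\tau_1,\dots,\tau_l,\tau)\mapsto\chi_1(\tau_1)\cdots\chi_l(\tau_l)\gamma(\tau)$$
extends to $\mathbb C^{l+1}$. It gives an equivariant $\mathbb Q$-Gorenstein family of klt Fano varieties with central fiber $Y$. We fix an equivariant isomorphism $\mathcal O(1)\cong-rK$ on this family. Then $L$ is defined on all fibers, and it is continuous along continuous families of metrics [LWX, Appendix I].

Let $M_\tau\cong M$ be the fiber over $\gamma(\tau)$. Let $G_\tau$ be the $L^2$ form of $(\phi_{FS},\mu_{\phi_{FS}})$ on it.

**Lemma 4.2.** *If $d(G,G_{k,t})\le b$, where $b\ge1$, and $m(t)\le1$, then, uniformly in $G$,*
$$\mathcal D_k(G_{k,t})\le\mathcal D_k(G)+Cb\,m(t)+o(1).$$

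*Proof.* Write $G'=G_{k,t}$ and take $R\ge b$. Let $s_i$ be an adapted $G$-orthonormal basis, and let $G_R$ have the orthonormal basis $e^{R\lambda_i/2}s_i$. The function $L(FS(G_R))$ is convex in $R$. It converges as $R\to\infty$, because the metrics converge in our family to a metric on $W$. Hence $L(FS(G_R))\le L(FS(G))$.

Choose a $G'$-orthonormal basis $s'_j$ such that $e^{a_j/2}s'_j$ is $G_R$-orthonormal. Put $f=\sum a_j|s_j'|^2/(k\sum|s'_j|^2)$. By convexity of $L$, the entropy inequality and Jensen's inequality,
$$\begin{aligned}L(FS(G'))-L(FS(G))&\le-\int f\,d\mu_{\phi_t}+o(1)\\&\le RH(t)+R\log\frac{\sum e^{-a_j/kR}}{d_k}+o(1).\end{aligned}\tag{4.1}$$

Let $B=(G'(s_i,s_j))$ and $\beta_\lambda=\log\det(G'^\lambda/G^\lambda)$. For $y\in\mathbb R$ put $I_y=\{i:\lambda_i\ge y\}$. Expanding in principal minors,
$$\prod_j(1+e^{a_j-Ry})=\sum_I\det B_I\ e^{R\sum_{i\in I}(\lambda_i-y)} .$$
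Adding or removing one index changes a minor by a factor at most $e^{bk}$. Comparing each $I$ with $I_y$, we obtain
$$\sum(a_j-Ry)_+\le R\sum(\lambda_i-y)_++\sum_{\lambda\ge y}\beta_\lambda+\sum\log\big(1+e^{bk-R|\lambda_i-y|}\big).$$
Subtract the identity $\sum(a_j-Ry)=R\sum(\lambda_i-y)+\sum\beta_\lambda$, and integrate against $e^{-y/k}dy/(Rk^2)$. The last sum contributes at most $Cb^2R^{-2}\sum e^{-\lambda_i/k}$. Therefore
$$\sum e^{-a_j/kR}\le\Big(1+\frac{E_k(G')-E_k(G)}R+\frac{Cb^2}{R^2}\Big)\sum e^{-\lambda_i/k}.$$
With (4.1) and (2.1), this gives
$$\mathcal D_k(G')-\mathcal D_k(G)\le Rm^2+Cb^2/R+o(1).$$
Take $R=b/m$, or let $R\to\infty$ if $m=0$. ∎

Next we fix the constant in $E_k$. Take an orthonormal basis of $H^0(Y,-kK_Y)$ for $(\phi_Y,\mu_{\phi_Y})$ consisting of weight vectors for $\mathbb T$ and $\chi$. Multiply its elements by $\sqrt{g_i}$ and call the result $e_i$. Lift the $e_i$ to polynomials of the same weights. By openness and equivariance, they form a basis on every fiber of our family, and this basis is adapted to $\mathcal F$.

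On $M_\tau$ we compute the determinants in $E_k$ in the basis $e_i$. This normalization differs from a fixed one by a harmonic function of $\tau$. On $Y$ put
$$\psi_k=\frac1k\log\sum|e_i|^2,\qquad I_k=L(\psi_k).$$
By Lemma 9.1(b), $|\psi_k-\phi_{FS}|\le C$.

**Lemma 4.3.** *There are $\delta_k\to0$ such that, on $M_\tau$ with $0<|\tau|\le1$,*
$$\mathcal D_k(G)\ge I_k-\delta_k\big(1+d(G,G_\tau)\big).$$

*Proof.* Let $\mathsf b_k=e^{k(\psi_k-\phi_Y)}$, so that $\int\mathsf b_k\,d\mu_{\phi_Y}=1$. The ordinary Bergman density $\rho_k$ satisfies $\rho_k/d_k\to e^{\theta-H_\infty}$ in $C^1_{loc}(Y^{reg})$, by the usual peak section argument. Differentiating $\rho_k$ along $\xi$ shows that the mean of $\lambda_i/k$, weighted by the terms of $\rho_k$, tends to $\theta$. Jensen's inequality and (2.1) then give $\liminf\mathsf b_k\ge1$. Hence $\mathsf b_k\to1$ in $L^1$, and
$$\delta_k':=\|\mu_{\psi_k}-\mathsf b_k\mu_{\phi_Y}\|_{L^1}\to0 .$$

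Order the weights on $V_k$ first by $\xi$ and then by $\chi$. This order is induced by a cocharacter in the cone of $\chi_1,\dots,\chi_l,\chi$, which degenerates $M_\tau$ to $Y$. Take a $G$-orthonormal basis adapted to this order. After unitary changes of both bases within the weight spaces, its leading terms are $e^{a_i/2}e_i$. Then $E_k(G)=\sum g_ia_i/k$. By Lemma 9.1(b) and (c), $|a_i|\le k(C+d(G,G_\tau))$.

Along this degeneration $L$ is subharmonic, radial and continuous. Using also its convexity on $Y$ [BBEGZ, Appendix C], we get
$$L(FS(G))\ge L\Big(\frac1k\log\sum e^{a_i}|e_i|^2\Big)\ge I_k+\sum\frac{a_i}k\int|e_i|^2e^{-k\psi_k}d\mu_{\psi_k}.$$
Since $g_i=\int|e_i|^2e^{-k\psi_k}\mathsf b_k\,d\mu_{\phi_Y}$, the last sum differs from $E_k(G)$ by at most $\delta_k'\max|a_i|/k$. ∎

## 5. Proof of Proposition 2.4

We construct a form on which $\mathcal D_k$ is almost minimal.

**Lemma 5.1.** *There are $C_1,C$, independent of the disc, with the following property. Let $0<\rho\le1$, $0<\epsilon\le\frac12$ and $C_1\sup_{|\tau|\le\rho}\Psi\circ\gamma\le\epsilon$. Then for large $k$ there are $\tau$ with $|\tau|=\rho$ and a form $G$ on $M_\tau$ such that*
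$$d(G,G_\tau)\le C,\qquad\mathcal D_k(G)\le I_k+C\epsilon .$$

*Proof.* On $M_\tau$ put $\psi=FS(G)$, $\varphi=(1-\epsilon)\psi+\epsilon\phi_*$ and
$$\mathcal G=\frac{L(\varphi)-\epsilon L(\phi_*)}{1-\epsilon}-E_k(G),\qquad\Pi=\epsilon\big(E_k(G)-a(G)-\Theta\big)_+ .$$
Here $a(G)$ is the largest $a$ with $G\le e^{-ka}G_\tau$. The large constant $\Theta$ may depend on the disc, but not on $k$.

Both functionals are scale invariant. We normalize $v=\psi-\phi_{FS}$ by $\sup v=0$. Then $G\ge G_\tau$ and $d(G,G_\tau)=-a(G)$.

*Step 1: coercivity.* Let $\mathrm{Ent}$ be the entropy of $\mu_\varphi$ relative to $\mu_{\phi_*}$:
$$\mathrm{Ent}=L(\varphi)-L(\phi_*)-(1-\epsilon)\int(\psi-\phi_*)\,d\mu_\varphi .$$
Jensen's inequality gives $L(\psi)\le L(\varphi)+\epsilon\int(\psi-\phi_*)\,d\mu_\varphi$. Hence $\mathcal G\ge\mathcal D_k+\epsilon\,\mathrm{Ent}$. By Lemma 9.1(a) and the entropy inequality,
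$$\int(-v)\,d\mu_\varphi+|L(\varphi)-L(\phi_*)|\le C(1+\mathrm{Ent}). \tag{5.1}$$
It follows that
$$d(G,G_\tau)\le\Theta+\Pi/\epsilon-E_k\le C'(1+\mathrm{Ent})+\Pi/\epsilon+\mathcal G,$$
where $C'$ is independent of $k$ and $\tau$. Inserting this in Lemma 4.3, we get for large $k$
$$\mathcal G+\Pi\ge I_k-\epsilon+\tfrac13(\epsilon\,\mathrm{Ent}+\Pi). \tag{5.2}$$
In particular, $d(G,G_\tau)$ is bounded on sublevel sets of $\mathcal G+\Pi$.

*Step 2: minimization.* Consider the form with orthonormal basis $e_i$, and let $\tau\to0$. For this form $E_k=0$, and eventually $\Pi=0$ if $\Theta$ is large. The limit of $\mathcal G$ is at most $I_k+C_0\epsilon$, where $C_0$ depends only on the bound for $\psi_k-\phi_*$. So for small $\delta>0$, the function
$$\Xi(\tau,G)=\mathcal G+\Pi-C_1\Psi(\gamma(\tau))+\delta\Big(\log\frac\rho{|\tau|}+\rho^2-|\tau|^2\Big),\qquad0<|\tau|\le\rho,$$
has infimum at most $I_k+(C_0+1)\epsilon$. By Step 1 the infimum is attained, say at $(\tau,G)$. There $\mathcal G+\Pi\le I_k+(C_0+2)\epsilon$. By (5.2), $\mathrm{Ent}$ is bounded in terms of $C_0$ alone.

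*Step 3: the $C^0$-estimate.* Decrease $G$ by a rank one perturbation. This does not decrease $a(G)$, so the variation of $\Pi$ is at most $\epsilon$ times that of $E_k$. Minimality therefore gives
$$\int|s|^2e^{-k\psi}d\mu_\varphi\ge(1-\epsilon)(\min g_i)\,G(s),\qquad s\in V_k .$$
With (5.1) and (2.1), this verifies the hypotheses of Proposition 9.2. Hence
$$d(G,G_\tau)\le C,\qquad\mu_\varphi\le C_2\,\mu_{\phi_*},$$
with constants independent of $\Theta$, $C_1$, $\epsilon$, $k$ and the disc. By Lemma 4.3, $E_k(G)-a(G)$ is then bounded independently of $\Theta$ and $k$. So if $\Theta$ was chosen large enough, $\Pi$ vanishes near $(\tau,G)$.

*Step 4: the minimum lies on the boundary.* Suppose $|\tau|<\rho$, and use the parameter $\tau e^z$. Apply the equality case of Lemma 3.1 to $\phi_*$, with the Kähler metric $\omega=\omega_\psi$. We obtain $u$ with
$$\Psi_{z\bar z}=\int\big(\partial\bar\partial\phi_*(\mathsf v,\bar{\mathsf v})+|\bar\partial Z|^2\big)\,d\mu_{\phi_*}.$$
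Let $B$ be given by Lemma 3.2 for this $u$ and for $\varphi$. Let $\mathbf s$ be $G$-orthonormal, and define $G(z)$ by declaring $\mathbf s+zB\mathbf s$ orthonormal. Since $|\mathbf s|^2=e^{k\psi}$ and $\sum\nabla s_i\otimes\overline{\nabla s_i}\,e^{-k\psi}=k\omega$,
$$\int\partial\bar\partial FS(G(z))(\mathsf v,\bar{\mathsf v})\,d\mu_\varphi\le\frac1k\int|B\mathbf s-\hat u\mathbf s|^2e^{-k\psi}d\mu_\varphi\le\frac1k\int|\bar\partial Z|^2d\mu_\varphi .$$
Now apply the inequality of Lemma 3.1 to $\varphi$, with the same $u$. It gives
$$L(\varphi)_{z\bar z}\le2C_2\Psi_{z\bar z}.$$

The function $L(\phi_*)$ is subharmonic, and so is $E_k(G(z))$. Indeed, $g_\lambda$ decreases in $\lambda$. So, up to a harmonic function, $E_k$ is a nonnegative combination of the subharmonic functions $\log\det(G(z)|_{\mathcal F^\lambda})$. Thus $\mathcal G_{z\bar z}\le4C_2\Psi_{z\bar z}$. With $C_1=4C_2$ we get $\Xi_{z\bar z}<0$, which is impossible at a minimum.

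Hence $|\tau|=\rho$, and $\mathcal D_k(G)\le\mathcal G\le I_k+(C_0+2)\epsilon$. ∎

*Proof of Proposition 2.4.* Apply Lemma 5.1 with $\rho=e^{-\sigma}$ and any $\epsilon\le\frac12$ larger than $C_1\sup_{|\tau|\le\rho}\Psi\circ\gamma$. Such $\epsilon$ exist for large $t$. By (A) and Lemma 2.1, $d(G,G_{k,t})\le C(1+\sigma)$ after rescaling $G$. So Lemma 4.2 gives
$$\mathcal D_k(G_{k,t})\le I_k+C\epsilon+C(1+\sigma)m(t)+o(1).$$
For fixed $t'$, Lemma 4.3 gives $\mathcal D_k(G_{k,t'})\ge I_k-o(1)$. Subtracting proves the proposition. ∎

## 6. Proof of Proposition 2.2

*Step 1: the metric $\phi_*$.* Let $\nu(y)=c|y(y-1)|^{-3/2}$ be a probability density on $\mathbb C$, and let $\beta=1/(3r)$. For $z\in\mathbb C^{N+1}\setminus0$ put
$$\Phi(z,y)=\sum_{j=0}^N\sum_{l=1}^6y_{jl}z_j^3,\qquad e^{-\phi_*(z)}=\int|\Phi(z,y)|^{-2\beta}\prod\nu(y_{jl}).$$
This has the required homogeneity. By Fourier transform,
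$$e^{-\phi_*(z)}=c\int_{\mathbb C}|\zeta|^{2\beta-2}\prod_j\hat\nu(\zeta z_j^3)^6\,dA(\zeta).$$
The function $\hat\nu$ is smooth away from $0$. It and its derivatives are $O(|\zeta|^{-1/2})$ at infinity. Near $0$ we have $|D\hat\nu|\le C$ and $|D^2\hat\nu|\le C/|\zeta|$. Hence $\hat\nu(\zeta z_j^3)$ is $C^2$ in $z_j$. Two derivatives of the integrand are $O(|\zeta|^{2\beta-3})$ at infinity, locally uniformly in $z\ne0$. So $\phi_*$ is $C^2$.

*Step 2: a variation of Hodge structure.* We have $e^{-L(\phi_*(\mathbf s))}=c\int|\Omega|^2$, where
$$\Omega=\Phi(\mathbf s,y)^{-\beta}\bigwedge\big(y_{jl}(y_{jl}-1)\big)^{-3/4}dy_{jl}$$
is a multivalued top form on $M\times(\mathbb P^1)^{6(N+1)}$. It has no zeros, since its pole order along $y_{jl}=\infty$ is $\frac12-\beta>0$.

Over a Zariski open set $O^\circ\subset O\setminus\{o\}$, take the associated cyclic covers and resolve them equivariantly. We get a smooth projective family, of fiber dimension $n'$, on which $\Omega$ is holomorphic. A holomorphic top form of the same character is $f\Omega$ for a rational function $f$ on the product. Square integrability excludes poles, so $f$ is constant.

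Thus this eigenspace of the primitive middle cohomology is a polarized variation $\bigoplus_{p\ge0}\mathcal E_p$ with $\mathcal E_0=\mathbb C\Omega$. Its flat Hermitian form $Q$ equals $(-1)^p\|\cdot\|^2$ on $\mathcal E_p$. If $\vartheta$ is the Higgs field, Griffiths' formula reads
$$-\partial\bar\partial\log\|\Omega\|^2=\|\vartheta\Omega\|^2/\|\Omega\|^2=\|\Omega\wedge\nabla\Omega\|^2/\|\Omega\|^4. \tag{6.1}$$
The same construction without the factor $M$ shows that $\phi_*$ is psh.

Let $\pi:\tilde O\to\overline O$ be a resolution on which $O^\circ$ has normal crossing boundary and $D=\pi^{-1}(o)$ is a divisor. Near a point of $D$, the pulled back family of Fano varieties is $\mathbb Q$-Gorenstein with klt fibers. We normalize $\Omega$ by a local isomorphism $\mathcal O(1)\cong-rK$.

After a ramified cover we work on a polydisc, with coordinates now called $z_i$, where the monodromy is unipotent. In a flat frame, sections have the form $e^{\sum N_i\log z_i}f(z)$ with commuting nilpotent $N_i$. We use the following results of [Sc], [CKS], [Ka].

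* On a punctured disc, $\|\vartheta(w\partial_w)\|\le C/|\log|w||$.
* Fix an ordering of the coordinates and $\varepsilon>0$. On the sector where each $-\log|z_i|$ is at least $\varepsilon$ times the next, there is a flat basis in which
$$\big\|e^{\sum N_i\log z_i}f\big\|^2\asymp\sum|f_j|^2\ell_j. \tag{6.2}$$
Here the $\ell_j$ are Laurent monomials in the $-\log|z_i|$.
* A flat section killed by all $N_i$ has bounded norm.

*Step 3: the limit of $\Omega$.* On a disc transversal to the boundary at a general point, $\|\Omega\|^2$ extends continuously to the center. This follows from inversion of adjunction ([Li], [LWX, Appendix I], [DGG, Lemma 4.4]).

So the vector $f$ representing $\Omega$ is holomorphic. Along $z_i=0$ it lies in $\mathsf F^{n'}\cap\mathsf W_{n'}$ for the limit mixed Hodge structure. Since $\mathsf F^{n'-1}\cap\mathsf W_{n'-2}=0$, we get $N_if=0$ there.

Thus $\Omega-f$ is a finite sum of holomorphic vectors multiplied by products of factors $z_i\log^pz_i$. In particular, $\|\Omega\|^2=Q(\Omega,\Omega)$ is continuous on the whole polydisc. It is positive by Fatou's lemma.

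All fibers over $D$ equal $Y$, so $\log\|\Omega\|^2$ is pluriharmonic along $D$. Near a general point of a component $z_1=0$ of $D$, its Levi form in the tangential directions is therefore $O(|z_1|^{1/2})$. By (6.1) and (6.2), the tangential part of $\Omega\wedge\nabla\Omega$ vanishes on $D$. So the line spanned by the limit of $\Omega$ is locally constant along $D$.

By continuity this line is spanned by $\Omega_0=f(0)$, which is killed by all $N_i$. Hence $\Omega_0$ is a single-valued flat section, and $f$ is proportional to $\Omega_0$ on $D$.

Rescale so that $Q(\Omega_0,\Omega_0)=Q(\Omega,\Omega_0)=1$, and put
$$\eta=\Omega-\Omega_0,\qquad\Psi=-\log Q(\Omega,\Omega).$$
The flat line is canonical, so these functions $\Psi$ agree on a neighborhood of $D$. The difference $\Psi-L(\phi_*)$ is pluriharmonic, hence constant on the fibers of $\pi$ over $O$. So $\Psi$ descends to a $C^2$ function on $O$ near $o$. By continuity it suffices to prove $\Psi\ge0$ and (2.2) on $O^\circ$.

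*Step 4: $\eta$ almost lies in $\mathcal E_1$.* The section $\eta$ has bounded norm, and its components in the finitely many bases of (6.2) vanish on $D$. After a further resolution, these components and the $z_i$ are monomials times units in finitely many charts with coordinates $w$.

Given a point, let $w_1$ be the smallest of the coordinates whose divisors lie over $o$. Then $-\log|w_1|\ge cR$. Follow the path $w(\sigma)=(e^{-\sigma}w_1,w_2,\dots)$. Each component of $\eta$ decays at least like $e^{-\sigma}$, and each $\ell_j$ changes at most polynomially in $\sigma$. The path splits into a bounded number of intervals, each inside one sector. Hence
$$\|\eta(w(\sigma))\|\le Ce^{-\sigma/2}\|\eta(w)\|. \tag{6.3}$$
Starting such a path at the edge of the chart also gives $\|\eta\|\le Ce^{-cR}$.

Write $\eta=\sum\eta_p$ with $\eta_p\in\mathcal E_p$. The connection $\nabla$ is the sum of $\vartheta+\vartheta^*$ and a unitary connection preserving each $\mathcal E_p$. Since $\nabla\eta=\nabla\Omega$ lies in $\mathcal E_0\oplus\mathcal E_1$, along the path we have
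$$\Big|\frac d{d\sigma}\|\eta_{\ge2}\|\Big|\le C\|\vartheta\|\,\|\eta\|\le\frac CR\|\eta\|.$$
Integrating and using (6.3), we get $\|\eta_{\ge2}\|\le CR^{-1}\|\eta\|$.

*Step 5: conclusion.* Let $I=Q(\Omega,\Omega)=1+Q(\eta,\eta)$. Then $\eta_0=(1-I^{-1})\Omega$, which is $O(\|\eta\|^2)$. By Step 4,
$$1-I=\|\eta_1\|^2\big(1+O(R^{-2})\big).$$
So $0\le1-I\le\Psi\le Ce^{-cR}$.

Finally, $\nabla\Omega=-\partial\Psi\,\Omega+\vartheta\Omega$. Differentiating $Q(\Omega,\Omega_0)=1$ gives
$$\partial\Psi=Q(\vartheta\Omega,\Omega_0)=\langle\vartheta\Omega,\eta_1\rangle .$$
By (6.1), $|\partial\Psi|^2\le I\|\eta_1\|^2\,\partial\bar\partial\Psi$. This proves (2.2). ∎

## 7. Proof of Theorem 1.1

Put $y_j=2^jm(2^j)$ and $\ell(t)=\int_t^\infty\sqrt{-H'}$. By monotonicity of $m$, Lemma 4.1 and the Cauchy–Schwarz inequality,
$$y_{j+1}^2\le4\cdot2^jF(2^j),\qquad2^{j/2}\ell(2^j)\le\sum_{i\ge0}2^{-i/2}y_{j+i}. \tag{7.1}$$

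First take $x=x'_t$ in Lemma 2.1. Since $\Psi$ is bounded, Proposition 2.4 and Corollary 2.3 give
$$F(t)\le C(1+\sigma)m(t)+Ce^{-c'\sigma}.$$
With $t=2^j$ and $\sigma=j/c'$, this yields $y_{j+1}^2\le Cjy_j+C$. Hence $y_j\le Cj$, and $\ell$ is finite.

By Lemma 3.3, the curve $x_t$ has finite length, so it converges. After a fixed unitary change of basis, its limit is $o$, and $|x_t-o|\le C\ell(t)$.

Write $x_t=\kappa_tx_t'$ with $\kappa_t$ unitary. The accumulation points of $\kappa_t$ fix $o$, so they lie in $P$ by (D). Modifying the adapted bases by such elements, we may assume $\kappa_t\to1$.

Now apply Lemma 2.1 to $x=x_t$. For $|\tau|=1$, join $\gamma(\tau)$ to $o$ by the path $\chi(\tau)e^{-sa}x_t$, $1\ge s\ge0$, followed by $\chi(\tau)x_{t'}$, $t'\ge t$. We measure lengths with $\partial\bar\partial\Psi$. The first piece has length at most $C|a|$, by Lemma 3.1 with $u=0$. The second has length at most $C\ell(t)$, by Lemma 3.3.

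By (2.2), $\sqrt\Psi$ is Lipschitz for this length, and it tends to $0$ at $o$. Thus $\Psi(\gamma(\tau))\le C\ell(t)^2$. Proposition 2.4 and Corollary 2.3 now give
$$F(t)\le C(1+\sigma)m(t)+Ce^{-c'\sigma}\ell(t)^2. \tag{7.2}$$

For $0<\delta<\frac1{10}$ let $S_\delta=\sup_je^{-\delta j}y_j$, which is finite. From (7.1) and (7.2),
$$S_\delta^2\le C+C(1+\sigma)S_\delta+Ce^{-c'\sigma}S_\delta^2,$$
with $C$ independent of $\delta$ and $\sigma$. Fix $\sigma$ with $Ce^{-c'\sigma}\le\frac12$, and let $\delta\to0$. We conclude that $y_j\le C$, that is, $m(t)\le C/t$. Then $\ell(t)\le Ct^{-1/2}$ by (7.1), and Lemma 3.3 gives the length estimate. ∎

## 8. Proof of Theorem 1.2

The upper bound follows from Theorem 1.1. For the lower bound, we show that the flow must travel a distance $c\log t$ relative to the ray of $\xi$.

On $H^0(W,-kK_W)$ put $\bar G_{k,t}=\bigoplus_\lambda e^{t\lambda}G_{k,t}^\lambda$. Let $d_2$ be the Riemannian distance between Hermitian forms modulo scalars, divided by $k\sqrt{d_k}$.

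In Lemma 4.1, choose the basis so that it diagonalizes the velocity on each graded piece. The eigenvalues of the velocity of $\bar G_{k,t}$ are then $k\log(p_i/g_i)+O(1)$, up to a common constant. Since $p_i\asymp g_i\asymp d_k^{-1}$, the squared speed is at most $C\sum g_i\log(g_i/p_i)+o(1)$. So Lemma 4.1 gives
$$d_2(\bar G_{k,t},\bar G_{k,2t})\le C\sqrt{tF(t)}+o(1). \tag{8.1}$$

Fix a large $t_0=2^{j_0}$. After scaling, let the eigenvalues of $\bar G_{r,t}$ relative to $\bar G_{r,t_0}$ range from $1$ to $e^b$. Let $l_0$ and $l_1$ be the extreme eigenvectors.

By (A) and Lemma 9.1(b), (c), the form $\bar G_{k,t}$ is within a factor $e^{Ck}$ of the squared sup norm of $FS(\bar G_{r,t})$. By Lemma 9.1(a), these sup norms are multiplicative up to $e^{Ck}$. Take $j\sim k/4$ and consider the subspaces $l_i^{(k-j)/r}H^0(W,-jK_W)$. The ratio $\bar G_{k,t}/\bar G_{k,t_0}$ is at most $e^{Ck+bj/r}$ on the first, and at least $e^{-Ck+b(k-j)/r}$ on the second. Both have dimension at least $cd_k$. By the min-max principle,
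$$d_2(\bar G_{k,t},\bar G_{k,t_0})\ge cb-C. \tag{8.2}$$

By Section 7, $|\gamma(1)-o|\le Ct^{-1/2}$. So $\lim_{\sigma\to\infty}e^{\sigma\xi}\gamma(1)$ is within $Ct^{-1/2}$ of $o$. This point has the form $q\bar x_{t_0}$, where $q\in GL_\xi$ has condition number at most $Ce^{b/2}$.

By hypothesis, $o$ lies in the closed invariant set $\overline{O_W}\setminus O_W$. This set has positive distance from $\bar x_{t_0}$. Hence
$$c\le|\bar x_{t_0}-q^{-1}o|\le Ce^{Cb}t^{-1/2},$$
and so $b\ge c\log t-C$.

Take $t=2^J$. Combining this with (8.1), (8.2), (7.2) for $\sigma=0$, and (7.1), we obtain
$$cJ\le C+C\sum_{j_0\le j<J}\sqrt{2^jF(2^j)}\le C+C\sum_{j\le J}\big(\sqrt{y_j}+y_j\big).$$
Therefore $\sum_{j\le J}y_j\ge cJ$ for large $J$. Since $\int_{2^{j-1}}^{2^j}m\ge y_j/2$, the theorem follows. ∎

*Proof of Corollary 1.3.* Here $\xi=0$, $W=M$ and $H_\infty=0$ [HL]. Since $h$ is bounded,
$$H=\int(he^h-e^h+1)\,MA\asymp\|h\|_{L^2}^2 .$$
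So $\|h_t\|_{L^2}\le C/t$. Apply Moser iteration to $\dot h=\Delta h+h-H$, using the uniform Sobolev inequality [Zh] and Perelman's scalar curvature bound. This gives $\|h_t\|_{C^0}\le C/t$. The smoothing lemma of [PSSW] (see [TZ, Lemma 4.3]) then bounds $\nabla h_t$ and $\Delta h_t$.

The derivative of the K-energy is $-\|\nabla h_t\|_{L^2}^2=O(t^{-2})$. The last assertion is Theorem 1.2. ∎

## 9. Appendix

Let $X$ be the variety of a point of $\overline O$ near $o$, and let $\mu=\mu_{\phi_{FS}}$. Pointwise norms of sections are taken with respect to $\phi_{FS}$ unless another weight is shown.

**Lemma 9.1.** *There are uniform constants $\alpha,C>0$ such that:*

(a) *$\int e^{-\alpha(v-\sup v)}d\mu\le C$ whenever $\phi_{FS}+v$ is psh.*

(b) *For $s\in H^0(X,-kK_X)$, the $L^2$ norm, the sup norm, and the least sup norm on $\mathbb P^N$ of a polynomial extension agree up to a factor $e^{Ck}$.*

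(c) *Suppose a one-parameter subgroup, unitary on $S^1$, degenerates $X$ within the given neighborhood of $o$. Then the leading term $s^\circ$ of $s$ on the central fiber satisfies $\sup|s^\circ|\le e^{Ck}\sup|s|$.*

*Proof.* Take a linear projection $\varpi$ to $\mathbb P^n$ whose center misses $Y$. It is finite on $X$. The pulled back Fubini–Study metric differs from $\phi_{FS}$ by a bounded function, so we may use it instead. Fix a small ball in $\mathbb P^n$ away from the branch locus.

(a) Let $\sup v=0$. The maximum and the sum of $v$ over the fibers of $\varpi$ are uniformly quasi-psh on $\mathbb P^n$. The maximum has supremum $0$, so $v\ge-C$ somewhere over the ball. The sheets over the ball are joined by chains of balls in $Y^{reg}$, and these persist in $X$. So the submean inequality bounds $v$ in $L^1$ on every sheet.

The sum is thus at least $-C$ somewhere, and it is at most $v$. Skoda's estimate on $\mathbb P^n$ gives $\int e^{-\alpha v}|J|^2d\mu\le C$, where $J$ is the Jacobian of $\varpi$. By Hölder's inequality, it remains to bound $\int|J|^{-2\delta}d\mu$ for a small rational $\delta$.

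Choose $\delta$ so that $(Y,\delta\operatorname{div}J)$ is klt. The section $J^r$ is a polynomial, of degree $e$ say. The integral is comparable to the sum of the squared Hodge norms of the multivalued forms $(s_j^e/J^r)^{\delta/r}\Omega$, where the $s_j$ are the coordinates. These norms are bounded on transversal discs by inversion of adjunction. The first part of Step 3 in Section 6 uses nothing more, so they are bounded near $D$. Fatou's lemma extends the bound from a dense set of fibers to all of them.

(b) The first two norms are compared by (a) and Jensen's inequality. The coordinate ring of $Y$ is Cohen–Macaulay, hence free over that of $\mathbb P^n$. A basis $b_j$ of it also serves for $X$. Write $s=\sum p_jb_j$. Solving for the $p_j$ on the sheets bounds them on the ball. Bernstein's inequality then bounds them on $\mathbb P^n$ by $e^{Ck}\sup|s|$.

(c) Extend $s$ homogeneously over the unit disc $\Delta$. Apply the maximum principle on the curves $\varpi^{-1}(\{p\}\times\Delta)$, on which the line bundle and the pulled back metric are trivial. ∎

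**Proposition 9.2.** *Let $X\cong M$, and let $G$ be a form on $V_k$ with $\psi=FS(G)=\phi_{FS}+v$ and $\sup v=0$. Suppose that a probability measure $\mu'$ satisfies*
$$\Lambda^{-1}\mu\le\mu'\le\Lambda e^{-v}\mu,\qquad\int(-v)\,d\mu'\le\Lambda,\qquad\int|s|^2e^{-k\psi}d\mu'\ge\frac{G(s)}{\Lambda d_k}\quad(s\in V_k).$$
*Then for large $k$ we have $G(s)\le e^{Ck}\|s\|^2_{L^2(\mu)}$ and $v\ge-C$, where $C$ depends only on $\Lambda$ and the constants of Lemma 9.1.*

*Proof.* Put $U_\sigma=\{v<-\sigma\}$ and $f(\sigma)=\mu'(U_\sigma)\le\Lambda/\sigma$. Call $|s|^2e^{-k\psi}\mu'$ the mass of $s$. Suppose that every element of a subspace $S$ has at least half of its mass in $U_\sigma$. Summing over a $G$-orthonormal basis of $S$ gives
$$f(\sigma)\ge\frac{\dim S}{2\Lambda d_k}. \tag{9.1}$$
We claim that for $\sigma\ge\sigma_0$ and $\eta>0$,
$$\mu(U_{\sigma+3\eta})\le C(1+\eta^{-N})\exp\Big(-\frac{c\eta}{f(\sigma)^{1/n}+1/k}\Big). \tag{9.2}$$

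Cover $\mathbb P^N$ by $C(1+\eta^{-N})$ balls, on each of which some unit linear form $l$ has $|l|^2\ge e^{-r\eta}$. Let $E$ be the part of $U_{\sigma+3\eta}$ in one ball. Let $j$ be the least positive multiple of $r$ with $d_j>2\Lambda d_kf(\sigma)$. Then $j\le C(kf(\sigma)^{1/n}+1)$, and $j\le k$ if $\sigma_0$ is large.

Consider $s=l^{(k-j)/r}s'$, where $s'\in V_j$ and $\sup|s'|=1$. Its mass outside $U_\sigma$ is at most $e^{k\sigma}$. By Lemma 9.1(a), $|s'|^2\ge(\mu(E)/C)^{j/\alpha}$ on half of $E$. So the mass of $s$ in $E$ is at least
$$e^{k(\sigma+2\eta)}(\mu(E)/C)^{1+j/\alpha}.$$
By (9.1) and the choice of $j$, this number must be less than $e^{k\sigma}$. This proves (9.2).

Taking $\eta=\sigma$ in (9.2) shows that $\int e^{-2v}d\mu\le C$ for large $k$. Hence $\mu'(E)\le C\mu(E)^{1/2}$ for every set $E$.

Next take $\eta=f(\sigma)^{1/2n}$. As long as $f(\sigma)\ge1/(2\Lambda d_k)$, we have $1/k\le Cf(\sigma)^{1/n}$. So, after enlarging $\sigma_0$,
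$$f(\sigma+3\eta)\le Cf(\sigma)^{-N/4n}\exp\big(-cf(\sigma)^{-1/2n}\big)\le\tfrac12f(\sigma).$$
Iterate this step. The increments are dominated by a geometric series, so we reach $\sigma_1\le C$ with $f(\sigma_1)<1/(2\Lambda d_k)$.

By (9.1), every section has more than half of its mass outside $U_{\sigma_1}$. Therefore
$$G(s)\le2\Lambda d_ke^{k\sigma_1}\sup|s|^2 .$$
Lemma 9.1(b) gives the first assertion. Applying it to powers of the coordinates gives $v\ge-C$. ∎
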